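\documentclass[10pt]{amsart}
\usepackage{amssymb}

\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cX{\mathcal{X}}
\def\a{\alpha}
\def\b{\beta}
\def\de{\delta}
\def\eps{\epsilon}
\def\th{\theta}
\def\ka{\kappa}
\def\l{\lambda}
\def\si{\sigma}
\def\d{\partial}
\def\grad{\nabla}
\def\indc{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lb}{\label}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Expl}[Thm]{Example}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Vlasov--Poisson with Rough Monokinetic Data]{The Vlasov--Poisson System for Monokinetic Measures with Typical Rough Momentum Profile}
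\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu^{in}=\rho^{in}(x)\de(\xi-U^{in}(x))$ be a monokinetic probability measure on $\bR^3_x\times\bR^3_\xi$. We study its evolution under the Vlasov--Poisson system, with the exact Coulomb or Newton force. When $U^{in}$ is smooth, the density becomes infinite as soon as the graph of $U^{in}$ folds. We show that this obstruction disappears for typical rough profiles. For each $\a<1$ and almost every phase $S^{in}\in C^{1,\a}$, the Cauchy problem with $U^{in}=\grad S^{in}$ has a unique local solution. For almost every $S^{in}\in C^1$ the solution is global, without any smallness assumption. For Gaussian profiles of any H\"older exponent less than $1$, the solution is global with high probability when the coupling is weak, and its density is continuous although the number of folds is infinite. These solutions are selected by the zero temperature limit, and by the classical limit of WKB states for a softened Coulomb potential. Two examples show that the restrictions to $\a<1$ and to almost every profile are needed.
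\end{abstract}

\maketitle

\section{Motivation}\lb{S-Motiv}

The Schr\"odinger--Poisson equation with initial datum of WKB type is
\be\lb{SP}
i\eps\d_t\psi_\eps=-\tfrac12\eps^2\Delta_x\psi_\eps+\ka(G\star|\psi_\eps|^2)\psi_\eps\,,\qquad\psi_\eps(0,x)=\sqrt{\rho^{in}(x)}\,e^{iS^{in}(x)/\eps}\,,
\ee
where $x\in\bR^3$ and $G(x)=1/(4\pi|x|)$. The force is repulsive if $\ka>0$ and attractive if $\ka<0$. As $\eps\to0$, the Wigner transform of $\psi_\eps$ is expected to converge to a solution of the Vlasov--Poisson system
\be\lb{VP}
\d_t\mu+\xi\cdot\grad_x\mu+\Div_\xi(E\mu)=0\,,\qquad E=\ka K\star\rho\,,\qquad K=-\grad G\,.
\ee
Here $\rho(t)$ is the $x$-marginal of $\mu(t)$, and the initial datum is the monokinetic measure
\be\lb{Mono}
\mu^{in}(x,\cdot)=\rho^{in}(x)\de_{U^{in}(x)}
\ee
with momentum profile $U^{in}=\grad S^{in}$. The problem (\ref{VP})--(\ref{Mono}) is also the basic model for cold plasmas and for cold dark matter.

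For smooth distribution functions, (\ref{VP}) was solved by Pfaffelmoser \cite{Pf}; see also \cite{Sch,LPe}.

\begin{Thm}\lb{T-Pf}
For each $\ka\in\bR$, each nonnegative $f^{in}\in C^1_c(\bR^6)$ generates a global classical solution of (\ref{VP}). Its energy is conserved, and its support is bounded on bounded time intervals.
\end{Thm}

Uniqueness holds if $\rho$ is bounded \cite{Loe} or has logarithmic singularities \cite{Miot}; see \cite{Ng} for a recent local theory with unbounded densities. The classical limit is known for mixed states whose Wigner transforms are bounded in $L^2$ \cite{LP,MM}. These results provide no solution with datum (\ref{Mono}).

In dimension $1$, measure data generate weak solutions \cite{ZM}, which arise as classical limits \cite{ZZM} and need not be unique \cite{MMZ}. In dimension $3$, the published results on (\ref{VP})--(\ref{Mono}) that we know of concern regular profiles, up to the time when the graph of $U^{in}$ first folds. Until then the problem reduces to the pressureless Euler--Poisson system, and both the classical limit \cite{Zh,AC} and the mean field limit \cite{Ser} are established. Superpositions of such flows are studied in \cite{BEH}.

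The difficulty past the first fold is already visible for a prescribed Hamiltonian flow $\Phi_t=(X_t,\Xi_t)$. Set $F_t(y):=X_t(y,U^{in}(y))$. Bardos, Golse, Markowich and Paul \cite{BGMP} proved the following result, under suitable bounds on the first and second derivatives of the Hamiltonian.

\begin{Thm}\lb{T-BGMP}
Let $U^{in}$ be continuous and sublinear at infinity, with $DU^{in}$ locally in the Lorentz space $L^{3,1}$. For each $t$ and a.e. $x$, the set $F_t^{-1}(\{x\})$ is finite, and the absolutely continuous part of $\rho(t)$ has density
$$
\sum_{y\in F_t^{-1}(\{x\})}\frac{\rho^{in}(y)}{|\det DF_t(y)|}\,.
$$
\end{Thm}

This density is unbounded near a smooth fold, so that the field which it generates is outside the uniqueness classes above. In applications, however, the profile is often too rough for Theorem \ref{T-BGMP}. In cosmology, for instance, it is commonly modelled by a fractional Brownian field \cite{VDFN}. Such a profile folds instantly and at every scale, so that there is no Euler--Poisson regime at all. We are led to the following questions.

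\smallskip\noindent
\textbf{Problem A.} To solve (\ref{VP})--(\ref{Mono}) for profiles which are only H\"older continuous.

\smallskip\noindent
\textbf{Problem B.} To construct global solutions of (\ref{VP})--(\ref{Mono}) for large data.

\smallskip\noindent
\textbf{Problem C.} To find the number of folds in these solutions.

\smallskip\noindent
\textbf{Problem D.} To obtain these solutions as limits of warm or quantum dynamics.

\smallskip
Our answers rest on the following observation. Let $U^{in}$ be a Gaussian field with H\"older exponent $h$. Conditionally on its Fourier modes of frequency less than $\l$, the expectation of $\mu^{in}$ is a local Maxwellian with thermal speed $\l^{-h}$. Thus $\mu^{in}$ is the limit of a martingale of warm distribution functions. Revealing the next dyadic block of modes changes the force by $\l^{-(3-h)/2}$. This is smaller than the thermal speed precisely when $h<1$.

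Several ideas come from elsewhere. That rough Gaussian fields have regular occupation densities is classical \cite{GH}. Its regularizing effect on differential equations, and the prevalence of this effect, are studied in \cite{CG,GG}. Iterations in which each frequency block is independent of the previous approximation are used for dispersive equations in \cite{Br,DNY}. Our stability estimates are variants of those in \cite{Loe,HJ,Miot,LaP,IJ}, and the treatment of large times for weak coupling follows \cite{BD}.

Section \ref{S-Main} states our answers to Problems A--D, and section \ref{S-Expl} gives two counterexamples. Sections \ref{S-Flow}--\ref{S-CD} contain the proofs of the theorems. The counterexamples are justified in section \ref{S-ProofEx}.

\section{Main results I: Answering Problems A--D}\lb{S-Main}

\subsection{Assumptions on the solutions and on the initial data}

Throughout the paper, $\rho^{in}$ is a bounded probability density on $\bR^3$ with compact support. We write $\|\cdot\|_p$ for the norm of $L^p(\bR^3)$ and $[\cdot]_\b$ for the H\"older seminorm. We set $\la z\ra:=(1+|z|^2)^{1/2}$ and $\ell(r):=\ln(e+1/r)$. Balls are open.

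\begin{Def}\lb{D-Adm}
An admissible solution on $[0,T)$, where $0<T\le\infty$, is a narrowly continuous path of probability measures $\mu(t)$ which solves (\ref{VP}) in the sense of distributions and satisfies
$$
\rho(t)(B(x,r))\le m(t)\,r^3\ell(r)\qquad\hbox{for all }x\in\bR^3,\ r>0\,,
$$
with some $m\in L^1_{loc}([0,T))$.
\end{Def}

This bound makes $E(t,\cdot)$ bounded and continuous, so that the product $E\mu$ is defined. Any solution with $\rho\in L^1_{loc}([0,T);L^\infty)$ is admissible. Admissible solutions are determined by their initial data (Lemma \ref{L-Stab}).

In a Banach space, ``almost every'' is understood in the sense of prevalence \cite{HSY}.

\begin{Def}
A property holds for almost every element of a Banach space if it holds on a Borel set $\cG$, and if there is a random element $\Sigma$ with compactly supported law such that $\bP(S^0+\Sigma\in\cG)=1$ for every $S^0$.
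\end{Def}

Such sets $\cG$ are dense, and their class is stable under countable intersections. In finite dimension, they are the Borel sets of full Lebesgue measure.

Our model of a rough phase, for $0<h<1$, is the random Fourier series
\be\lb{DefSigma}
\Sigma_h(y):=\sum_{k\in\bZ^3\setminus\{0\}}|k|^{-5/2-h}\left(g_k\cos(k\cdot y)+g'_k\sin(k\cdot y)\right),
\ee
where the $g_k,g'_k$ are independent standard Gaussian variables. Almost surely, $\grad\Sigma_h\in C^\a_b$ for all $\a<h$.

\subsection{Answering Problem A: H\"older continuous profiles}

For $0<\gamma\le\frac14$, set
$$
w(t):=t^{-\gamma}\hbox{ if }t\le1\,,\qquad w(t):=t^{\gamma-3}\hbox{ if }t\ge1\,.
$$

\begin{Thm}\lb{T-Holder}
Let $0\le\a<h<1$ and $0<\gamma\le\frac14$ satisfy
\be\lb{CondExp}
\frac{h}{1-h}-\frac\a{1-\a}<\frac\gamma3\,.
\ee
Let $U^0\in C^\a_b(\bR^3;\bR^3)$ and $U^{in}:=U^0+\grad\Sigma_h$. For each $\eta>0$, there exist $A,\b,\ka_0>0$ with the following property. If $\ka\in\bR$ and $T\in(0,\infty]$ satisfy
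\be\lb{Small}
|\ka|\min(T,1)^{1/4}\le\ka_0\,,
\ee
then statements (a)--(c) hold on an event $\Omega'$ of probability at least $1-\eta$.

\smallskip\noindent
a) The problem (\ref{VP})--(\ref{Mono}) has a unique admissible solution on $[0,T)$.

\noindent
b) Its density $\rho$ is continuous on $(0,T)\times\bR^3$, and
$$
\|\rho(t)\|_\infty+\min(t,1)^{1/4}[\rho(t)]_\b\le Aw(t)\,.
$$
c) The field $E$ is of class $C^1$ in $x$ for $t>0$, and
\be\lb{WeakField}
\int_0^T\left(\|E(t)\|_\infty+(1+t)\|\grad E(t)\|_\infty\right)dt\le\tfrac1{10}\,.
\ee
\end{Thm}

In particular, for every $\ka$, there is almost surely a local solution. The probability that it is global tends to $1$ as $\ka\to0$. By (b), no caustic is formed.

Rescaling time shows that $\Sigma_h$ can be replaced by $c\Sigma_h$ for any $c>0$, with $\ka/c^2$ and $cT$ in place of $\ka$ and $T$. The coefficients in (\ref{DefSigma}) can also be replaced by any sequence comparable to $|k|^{-5/2-h}$. Indeed, the resulting field is distributed as the sum of $c\Sigma_h$ and of an independent field, whose gradient can be included in $U^0$.

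For given $\a$ and $\gamma$, condition (\ref{CondExp}) holds whenever $h>\a$ is close enough to $\a$. This leads to a statement with no reference to Gaussian fields.

\begin{Cor}\lb{C-Holder}
Let $0\le\a<1$, $0<\gamma\le\frac14$ and $\ka\in\bR$. For almost every $S^{in}\in C^{1,\a}_b(\bR^3)$, the problem (\ref{VP})--(\ref{Mono}) with $U^{in}=\grad S^{in}$ has a unique admissible solution on some interval $[0,T)$, with $\sup_{0<t<T}t^\gamma\|\rho(t)\|_\infty<\infty$.
\end{Cor}

\subsection{Answering Problem B: global solutions for large data}

The next theorem is deterministic. It extends Theorem \ref{T-Pf} to a class which contains singular measures.

\begin{Thm}\lb{T-Global}
Let $\mu^{in}$ be a compactly supported probability measure on $\bR^6$ such that, for some $C_0>0$,
\be\lb{Frost}
\mu^{in}(B(z,r))\le C_0\,r^6\ell(r)^{1/14}\qquad\hbox{for all }z\in\bR^6,\ r>0\,.
\ee
For every $\ka\in\bR$, the system (\ref{VP}) has a unique admissible solution on $[0,\infty)$ with initial datum $\mu^{in}$.
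\end{Thm}

Although a monokinetic measure is carried by a graph, it typically satisfies (\ref{Frost}).

\begin{Thm}\lb{T-Prev}
For almost every $S^{in}\in C^1_b(\bR^3)$, the measure (\ref{Mono}) with $U^{in}=\grad S^{in}$ satisfies (\ref{Frost}). Hence, for almost every $S^{in}\in C^1_b(\bR^3)$ and every $\ka\in\bR$, the problem (\ref{VP})--(\ref{Mono}) has a unique global admissible solution.
\end{Thm}

Condition (\ref{Frost}) forces the graph of $U^{in}$ to have dimension $6$, so that these profiles are not H\"older continuous. We do not know whether the solutions in Theorem \ref{T-Holder} are almost surely global for large $|\ka|$.

\subsection{Answering Problem C: the number of folds}

For a fixed Sobolev profile, Theorem \ref{T-BGMP} gives finitely many folds and a singular density. For a typical rough profile, both conclusions are reversed.

\begin{Thm}\lb{T-Folds}
In the setting of Theorem \ref{T-Holder}, let $t\in(0,T)$. Almost surely on $\Omega'$, the measure $\mu(t,x,\cdot)$ in the disintegration of $\mu(t)$ has no atom for $\rho(t)$-a.e. $x$. In particular, $F_t^{-1}(\{x\})$ is uncountable for $\rho(t)$-a.e. $x$.
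\end{Thm}

\subsection{On the zero temperature and classical limits (Problem D)}

Denote the Maxwellian by $M_\th(\xi):=(2\pi\th^2)^{-3/2}e^{-|\xi|^2/2\th^2}$. Let $\chi$ be a smooth radial probability density supported in the unit ball, and let $\chi_s$ be its dilation to the ball of radius $s$.

\begin{Thm}\lb{T-Limits}
Let $\eta,\ka,T$ and $\mu$ be as in Theorem \ref{T-Holder}.

\smallskip\noindent
a) Let $0<\vartheta\le1$. On a subset of $\Omega'$ of probability at least $1-2\eta$, the datum $\rho^{in}(x)M_\vartheta(\xi-U^{in}(x))$ generates an admissible solution $\mu_\vartheta$ on $[0,T)$. The Monge--Kantorovich distance from $\mu_\vartheta(t)$ to $\mu(t)$ is at most $C(1+t)\vartheta$, where $C$ is deterministic and independent of $t$ and $\vartheta$.

\noindent
b) Assume that $\a>0$, $T<\infty$, $U^{in}=\grad S^{in}$ and $\sqrt{\rho^{in}}\in H^1(\bR^3)$. Let $\psi_\eps$ solve (\ref{SP}) with $G$ replaced by $G\star\chi_{s(\eps)}$. There is an absolute constant $c>0$ such that, if $\eps^{c\a}\le s(\eps)\to0$, the Wigner transforms satisfy, on $\Omega'$,
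$$
W_\eps[\psi_\eps(t)]\to\mu(t)\quad\hbox{in }\mathcal S'(\bR^6)\,,\quad\hbox{uniformly in }t\in[0,T)\,.
$$
\end{Thm}

The potential is softened in statement (b) only. We have not been able to treat the case $s(\eps)=0$.

\section{Main results II: Examples and counterexamples}\lb{S-Expl}

In both examples, $\rho^{in}$ is the uniform density on the unit ball and $\ka\in\bR$ is arbitrary.

\subsection{On the condition $h<1$}

\begin{Expl}\lb{E-C1}
Let $U^{in}\in C^1_b$, with $DU^{in}(0)$ close enough to $\operatorname{diag}(-1,1,1)$, and let $T>3$. Then no solution of (\ref{VP})--(\ref{Mono}) satisfies statements (b) and (c) of Theorem \ref{T-Holder}.
\end{Expl}

If $h>1$, the field $\grad\Sigma_h$ is of class $C^1$, and $\grad^2\Sigma_h(0)$ is a nondegenerate Gaussian symmetric matrix. The situation above then has a positive probability, independent of $\ka$. Hence the conclusion of Theorem \ref{T-Holder} is false for $h>1$.

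\subsection{On the exceptional set of profiles}

\begin{Expl}\lb{E-Focus}
Let $0<\a<1$, and let $S^{in}(y)=-|y|^{1+\a}/(1+\a)$ on the unit ball. Then (\ref{VP})--(\ref{Mono}) has no admissible solution on any time interval.
\end{Expl}

Thus ``almost every'' cannot be replaced by ``every'' in Corollary \ref{C-Holder} or in Theorem \ref{T-Prev}.

\section{The force field and its flow}\lb{S-Flow}

We denote by $\Phi_t=(X_t,\Xi_t)$ the flow of $\dot X=\Xi$, $\dot\Xi=E(t,X)$, with $\Phi_0$ the identity.

\begin{Lem}\lb{L-Field}
Let $X^1,X^2$ be random vectors in $\bR^3$ with $|X^1-X^2|\le a$. Let $L\ge1$ and $0<\de\le1$, and assume that their laws $\rho^1,\rho^2$ satisfy
\be\lb{Morrey}
\rho^i(B(x,r))\le Lr^3\max(1,\de/r)^{1/2}\qquad\hbox{for all }x,r\,.
\ee
Then $\|K\star\rho^i\|_\infty\le CL$ and $\|K\star\rho^1-K\star\rho^2\|_\infty\le CL\ell(\de)(a+\de)$.
\end{Lem}

\begin{proof}
For $s\ge\de$, summing (\ref{Morrey}) over dyadic shells gives
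$$
\int_{|x-z|\le3s}\frac{\rho^i(dz)}{|x-z|^2}\le CLs\,,\qquad\int_{|x-z|>2s}\frac{\rho^i(dz)}{|x-z|^3}\le CL\ell(\de)\,.
$$
The first bound follows with $s=1$. For the second, take $s=a+\de$. If $|x-X^1|\le2s$, estimate $K(x-X^1)$ and $K(x-X^2)$ separately. Otherwise, their difference is at most $Ca|x-X^1|^{-3}$.
\end{proof}

We shall use a second order Gronwall inequality. Let $\Lambda\ge1$ and $m\ge1$, and let $a,b\ge0$ be locally bounded. If $a(t)\le\de+\int_0^tb$ and $b(t)\le\de+\int_0^tm\Lambda^2(a+\de)$, then
\be\lb{Gron}
a(t)+b(t)\le3\Lambda\de\exp\Big(\Lambda\int_0^tm\Big)\,.
\ee
Indeed, $D:=\Lambda(a+\de)+b$ satisfies $D(t)\le3\Lambda\de+\int_0^tm\Lambda D$.

\begin{Lem}\lb{L-Stab}
a) The field of an admissible solution has a unique flow $\Phi_t$, and $\mu(t)=\Phi_t\#\mu(0)$.

\noindent
b) Let $\mu^1,\mu^2$ be admissible solutions whose densities satisfy (\ref{Morrey}) with $L=m(t)L_0$, where $m,L_0\ge1$. Assume that $\mu^1(0)$ and $\mu^2(0)$ have a coupling carried by $\{|z-z'|\le\de\}$. With $\Lambda:=(L_0\ell(\de))^{1/2}$, one has
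$$
\sup_{|z-z'|\le\de}|\Phi^1_t(z)-\Phi^2_t(z')|\le3\Lambda\de\exp\Big(C_\ka\Lambda\int_0^tm\Big)\,.
$$
c) Admissible solutions are determined by their initial data. For small $t$, their flows are locally H\"older continuous of exponent $\frac12$.
\end{Lem}

\begin{proof}
We may take $m\ge1$ in Definition \ref{D-Adm}. An admissible solution then satisfies (\ref{Morrey}) for every $\de$, with $L=Cm\ell(\de)$. Lemma \ref{L-Field}, applied to $\rho(t)$ and one of its translates, gives
$$
|E(t,x)-E(t,x')|\le C_\ka m(t)\ell(\de)^2(|x-x'|+\de)\,.
$$
Consider a time interval on which $C_\ka\int m\le\frac14$. By (\ref{Gron}), two characteristics which are initially $\de$-close remain within $3\ell(\de)\de e^{\ell(\de)/4}\le C\de^{1/2}$ of each other. Characteristics are therefore unique. The superposition principle \cite[Theorem 3.4]{AmC} states that a probability solution of a continuity equation, whose vector field is bounded by $1+|z|$ times an integrable function of time, is a superposition of integral curves. This proves (a).

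For (b), let $a(t)$ and $b(t)$ be the suprema of $|X^1_t(z)-X^2_t(z')|$ and $|\Xi^1_t(z)-\Xi^2_t(z')|$ over $|z-z'|\le\de$. If $|x-x'|\le a(t)$, Lemma \ref{L-Field} applied to $X^1_t$ and $X^2_t+x-x'$ gives $|E^1(t,x)-E^2(t,x')|\le C_\ka m\Lambda^2(a+\de)$. We conclude by (\ref{Gron}).

For (c), take $L_0=C\ell(\de)$ in (b) and let $\de\to0$, on successive intervals where $\int m$ is small. The H\"older estimate was obtained in the proof of (a).
\end{proof}

\begin{Lem}\lb{L-Flow}
Let $E$ be a Borel field, of class $C^1$ in $x$, which satisfies (\ref{WeakField}). If $d\ge0$ is locally bounded, then
\be\lb{Lin}
d(t)\le ct+t\int_0^t\|\grad E(s)\|_\infty d(s)ds\quad\hbox{for all }t\quad\Longrightarrow\quad d(t)\le2ct\,.
\ee
Moreover $|D_yX_t(y,\xi)-I|\le t/5$ and $|D_\xi X_t(y,\xi)-tI|\le t/5$.
\end{Lem}

\begin{proof}
Apply Gronwall's inequality to $d(t)/t$. Then differentiate the identity $X_t=y+t\xi+\int_0^t(t-s)E(s,X_s)ds$, and use (\ref{Lin}) with $c=\frac1{10}$.
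\end{proof}

\section{Proofs of Theorem \ref{T-Holder} and of Corollary \ref{C-Holder}}\lb{S-Holder}

In this section, $C$ depends only on $h,\a,\gamma$ and $\rho^{in}$.

\subsection{Transport of local Maxwellians}

For $0<\th\le C$, let $\cX(\th)$ be the set of Borel fields $E$, of class $C^1$ in $x$, such that
$$
\int_0^T\Big(\|E\|_\infty+(1+t)\big(\|\grad E\|_\infty+(t\th)^{1/2}[\grad E]_{1/2}\big)\Big)dt\le\tfrac1{10}\,.
$$
This set increases as $\th$ decreases. We denote by $\varrho[E,f](t,\cdot)$ the density of $X_t\#(f\,dyd\xi)$.

Let $E\in\cX(\th)$ and $t>0$. By Lemma \ref{L-Flow}, the map $\xi\mapsto X_t(y,\xi)$ is a diffeomorphism of $\bR^3$ which multiplies distances by a factor in $[t/2,2t]$. Let $x\mapsto\zeta_t(x,y)$ be its inverse, and let $J_t:=|\det D_x\zeta_t|\in[t^{-3}/8,8t^{-3}]$. For $U\in C_b$ and $f(y,\xi)=\rho^{in}(y)M_\th(\xi-U(y))$, one has
\be\lb{Repr}
\varrho[E,f](t,x)=\int M_\th(\zeta_t(x,y)-U(y))J_t(x,y)\rho^{in}(y)dy\,.
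\ee
Set $r:=t\th$ and $F_t(y):=X_t(y,U(y))$. Then
\be\lb{Equiv}
\frac{|x-F_t(y)|}{2r}\le\frac{|\zeta_t(x,y)-U(y)|}\th\le\frac{2|x-F_t(y)|}r\,.
\ee
All our estimates are expressed in terms of
$$
\Gamma(t,x):=\int\omega_r(x-F_t(y))\rho^{in}(y)dy\,,\qquad\omega_r(x):=r^{-3}\la x/r\ra^{-4}\,.
$$

\begin{Lem}\lb{L-Max}
Let $E$ and $f$ be as above, and let $\varrho=\varrho[E,f]$.

\smallskip\noindent
a) One has $\|\Gamma(t)\|_1\le C$, $\|\Gamma(t)\|_\infty\le C\|\varrho(t)\|_\infty$ and $\|\varrho(t)\|_\infty\le Cr^{-3}$.

\noindent
b) Let $E'\in\cX(\th)$ and $0<u\le u_0$. Assume that $|x-x'|\le ur$ and
\be\lb{Close}
\int_0^T\left(\th^{-1}\|E-E'\|_\infty+t\|\grad(E-E')\|_\infty\right)dt\le u\,.
\ee
Then $|\varrho[E',f](t,x')-\varrho(t,x)|\le C_{u_0}u^{1/2}\Gamma(t,x)$. In particular,
\be\lb{Half}
[\varrho(t)]_{1/2}\le Cr^{-1/2}\|\varrho(t)\|_\infty\,.
\ee
c) Assume that $\|U\|_{C^\a}\le H$ with $H\ge1$. For $t\le1$,
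$$
\|\varrho(t)\|_\infty\le C_H\big(1+t^{\a/(1-\a)}/\th\big)^3\,.
$$
For all $t>0$, if $t/2\le t'\le t$ and $|t-t'|+|x-x'|\le ur$, then
$$
|\varrho(t,x)-\varrho(t',x')|\le CHr^{-3}u^{1/9}\,.
$$
\end{Lem}

\begin{proof}
Let $\nu:=F_t\#\rho^{in}$. By (\ref{Repr}) and (\ref{Equiv}),
\be\lb{Nu}
C^{-1}r^{-3}\nu(B(x,r))\le\varrho(t,x)\le C\Gamma(t,x)\le C^2\sup_zr^{-3}\nu(B(z,r))\,.
\ee
The last inequality uses $\sum_{k\in\bZ^3}\la k\ra^{-4}<\infty$. This gives (a).

For (b), fix $y$, and mark with a prime the objects attached to $E'$ and $x'$. By (\ref{Lin}), $|X_s(y,\xi)-X'_s(y,\xi)|\le2su\th$ for all $\xi$. Hence
$$
\tfrac t2|\zeta-\zeta'|\le|X_t(y,\zeta)-X_t(y,\zeta')|\le3ur\,,
$$
so that $|\zeta-\zeta'|\le6u\th$ and $|X_s(y,\zeta)-X'_s(y,\zeta')|\le14su\th$. The function $d(s):=|D_\xi X_s(y,\zeta)-D_\xi X'_s(y,\zeta')|$ therefore satisfies the hypothesis of (\ref{Lin}) with
$$
c=\int_0^T2s\left(\|\grad(E-E')\|_\infty+(14su\th)^{1/2}[\grad E]_{1/2}\right)ds\le C_{u_0}u^{1/2}\,.
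$$
It follows that $|J_t-J'_t|\le C_{u_0}u^{1/2}t^{-3}$. Besides,
$$
|M_\th(\zeta-U(y))-M_\th(\zeta'-U(y))|\le C_{u_0}u\,\th^{-3}\la(\zeta-U(y))/\th\ra^{-4}\,.
$$
Inserting both bounds in (\ref{Repr}) and using (\ref{Equiv}) proves (b).

For (c), suppose that $t\le1$ and $|F_t(y)-F_t(y')|\le2r$. Lemma \ref{L-Flow} gives $\frac12|y-y'|\le2r+4tH|y-y'|^\a$, so that $|y-y'|\le8r+(16tH)^{1/(1-\a)}$. Since $\rho^{in}$ is bounded, the first estimate follows from (\ref{Nu}).

For the second one, we may assume $u\le1$. The mean speed $\iint|\Xi_t|f$ is at most $CH$, so that $|\chi_s\star(\varrho(t)-\varrho(t'))|\le CHs^{-4}|t-t'|$. By (\ref{Half}) and (a),
$$
|\varrho(t,x)-\varrho(t',x')|\le Cr^{-7/2}(s+ur)^{1/2}+CHs^{-4}ur\,.
$$
Take $s=u^{2/9}r$.
\end{proof}

\subsection{A martingale of local Maxwellians}

Set $\l_n:=2^n$. Let $b_n$ be the part of $\grad\Sigma_h$ with $\l_n\le|k|<\l_{n+1}$. Let $U_n:=U^0+b_0+\ldots+b_{n-1}$, and let $\cF_n$ be the $\si$-algebra generated by $b_0,\ldots,b_{n-1}$.

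In view of Theorem \ref{T-Limits} (a), we allow an initial thermal speed $\vartheta\in[0,1]$. No constant will depend on $\vartheta$, and Theorem \ref{T-Holder} is the case $\vartheta=0$. Define
$$
\th_n^2:=\vartheta^2+\tfrac13\sum_{|k|\ge\l_n}|k|^{-3-2h}\,,\qquad f_n(y,\xi):=\rho^{in}(y)M_{\th_n}(\xi-U_n(y))\,.
$$
Then $\l_n^{-h}/C\le\th_{n+1}\le\th_n\le C\th_{n+1}$ and $\th_0\le C$. By the cubic symmetry of $\bZ^3$, the vector $b_n(y)$ is Gaussian with covariance $(\th_n^2-\th_{n+1}^2)I$. Hence $\bE(f_{n+1}|\cF_n)=f_n$.

Bernstein's inequality gives $\|b_n\|_{C^{\a'}}\le C_q\l_n^{\a'+3/q}\|b_n\|_{L^q([0,2\pi]^3)}$. Taking $q$ large, we find
\be\lb{SumB}
\bE\sum_n\|b_n\|_{C^{\a'}}<\infty\qquad\hbox{for each }\a'<h\,.
\ee

\begin{Lem}\lb{L-Fluct}
Let $E\in\cX(\th_n)$ be $\cF_n$-measurable, and let $R:=\varrho[E,f_{n+1}-f_n]$. Let $r=t\th_n$, and let $\Gamma$ be associated with $E$ and $f_n$. Denote by $\|\cdot\|_{(q)}$ the $L^q$ norm for the conditional probability given $\cF_n$. For $2\le q<\infty$,
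$$
\|R(t,x)\|_{(q)}+r^{-1}\|K\star R(t,x)\|_{(q)}\le C_q(\l_nr)^{-3/2}\Gamma(t,x)^{1/2}\,.
$$
\end{Lem}

\begin{proof}
By (\ref{Repr}), $R(t,x)$ and the components of $K\star R(t,x)$ have the form $Z-\bE(Z|\cF_n)$, with
$$
Z=\int\Psi(y,b_n(y))\rho^{in}(y)dy\,.
$$
In the first case $\Psi(y,b)=M_{\th_{n+1}}(\zeta_t(x,y)-U_n(y)-b)J_t(x,y)$. In the second, $\Psi$ is the convolution of this function with $K$ in the variable $x$.

Given $\cF_n$, the variable $Z$ is a smooth function of a finite standard Gaussian vector $g$. The Gaussian Poincar\'e inequality \cite[Theorem 2.2]{Pis} states that $\|Z-\bE(Z|\cF_n)\|_{(q)}\le C_q\|\grad_gZ\|_{(q)}$. The support of $\rho^{in}$ meets finitely many period cells, so that Bessel's inequality gives
$$
|\grad_gZ|^2\le C\l_n^{-3-2h}\int|\grad_b\Psi(y,b_n(y))|^2\rho^{in}(y)dy\,.
$$
By Minkowski's inequality,
\be\lb{Poinc}
\|Z-\bE(Z|\cF_n)\|_{(q)}^2\le C_q\l_n^{-3}\int\|\th_n\grad_b\Psi(y,b_n(y))\|^2_{(q)}\,\rho^{in}(y)dy\,.
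\ee
Now $\th_n|\grad M_{\th_{n+1}}(v-b)|\le C\th_n^{-3}\la v/\th_n\ra^{-4}\la b/\th_n\ra^4$, and $b_n(y)/\th_n$ has uniformly bounded moments of each order. By (\ref{Equiv}), the norm under the integral in (\ref{Poinc}) is at most $C_q\omega_r(x-F_t(y))$ in the first case, and $C_q(|K|\star\omega_r)(x-F_t(y))$ in the second. It remains to note that $\omega_r^2\le r^{-3}\omega_r$, and that $|K|\star\omega_r\le Cr^{-2}\la\cdot/r\ra^{-2}$, whose square is $C^2r^{-1}\omega_r$.
\end{proof}

\subsection{Choice of parameters and a contraction estimate}

By (\ref{CondExp}), we can fix $0<\si\le(1-h)/4$ such that
\be\lb{DefSi}
\frac h{1-h-\si}-\frac\a{1-\a}\le\frac\gamma3\,.
\ee
Set
$$
p:=\frac{302}\si\,,\quad\b:=\frac\si8\,,\quad\tau_n:=\l_n^{-(1-h-\si)}\,,\quad\de_n:=\l_n^{\si-(3-h)/2}\,,\quad T_1:=\min(T,1)^{1/4}\,.
$$
We measure fields in the norm
$$
\|E\|_*:=\int_0^T\|E(t)\|_p\,\varpi(t)dt\,,\qquad\varpi(t):=t^{-3/p}(1+t)^{1/p}\ge w(t)^{1/p}\,.
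$$
Since $\gamma\le\frac14$ and $p\ge24$, checking the exponents at $0$ and at infinity shows that
\be\lb{Ints}
\int_0^T\Big(\varpi w^{-1/p}\big(tw+t^{-1/2}w^{1/2}+w^{2/3}\big)+(1+t)(1+|\ln t|)w\Big)dt\le CT_1\,.
\ee

\begin{Lem}\lb{L-Contr}
Let $E,E'$ be as in Lemma \ref{L-Flow}. Let $(y,\xi,\xi')$ be a random vector with $\|\xi-\xi'\|_{L^p}\le d_0$. Assume that $X_t(y,\xi)$ and $X'_t(y,\xi')$ have densities $\rho(t),\rho'(t)\le Aw(t)$, with $A\ge1$. Then
\begin{align*}
d(t):=\|X_t(y,\xi)-X'_t(y,\xi')\|_{L^p}&\le2t\big(d_0+A^{1/p}\|E-E'\|_*\big)\,,\\
\|K\star(\rho-\rho')\|_*&\le CAT_1\big(d_0+\|E-E'\|_*\big)\,.
\end{align*}
\end{Lem}

\begin{proof}
One has
\be\lb{ForceLp}
\|E(t,X_t)-E'(t,X'_t)\|_{L^p}\le\|\grad E\|_\infty d(t)+(Aw)^{1/p}\|E-E'\|_p\,,
\ee
and (\ref{Lin}) gives the first bound.

Let $p'$ be the conjugate exponent, let $\phi\in C^\infty_c(\bR^3)$, and set $v:=K\star\phi$. Let $\mathcal M$ be the maximal function of $|\grad v|$. We use two classical facts: $\|\mathcal M\|_{p'}\le C\|\phi\|_{p'}$, and $|v(x)-v(x')|\le C|x-x'|(\mathcal M(x)+\mathcal M(x'))$. By H\"older's inequality,
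$$
\Big|\int v\,(\rho-\rho')dx\Big|\le Cd(t)(Aw)^{1/p'}\|\phi\|_{p'}\,.
$$
Hence $\|K\star(\rho-\rho')(t)\|_p\le Cd(t)(Aw)^{1-1/p}$, and we conclude by (\ref{Ints}).
\end{proof}

\subsection{Proof of Theorem \ref{T-Holder}}

We perform one step of Picard iteration for each frequency block. Starting from $E_0:=0$, and as long as $E_n\in\cX(\th_n)$, set
$$
\rho_n:=\varrho[E_n,f_n]\,,\qquad E_{n+1}:=\ka K\star\rho_n\,.
$$
Both are $\cF_n$-measurable. We split $\rho_{n+1}-\rho_n=R_n+D_n$, where
$$
R_n:=\varrho[E_n,f_{n+1}-f_n]\,,\qquad D_n:=\varrho[E_{n+1},f_{n+1}]-\varrho[E_n,f_{n+1}]\,.
$$
We shall choose $H\ge1$ large, then $A\ge H^2$ large, and finally $\ka_0$ small.

\subsubsection{The event $\Omega'$}

Let $\Omega_n\in\cF_n$ be the event where $E_n$ is defined and belongs to $\cX(\th_n)$, and where $\|\rho_n(t)\|_\infty\le Aw(t)$ for all $t$. On $\Omega_n$, Lemmas \ref{L-Fluct} and \ref{L-Max} (a) give, with $r=t\th_n$,
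$$
\bE\left(\|R_n(t)\|^p_p+r^{-p}\|K\star R_n(t)\|_p^p\,\big|\,\cF_n\right)\le C(\l_nr)^{-3p/2}(Aw(t))^{p/2-1}\,.
$$
By (\ref{Ints}), this implies
$$
\bE\big(\|K\star R_n\|_*\,\big|\,\cF_n\big)\le CA^{1/2}T_1\l_n^{-(3-h)/2}\,.
$$
Next define $Y_n\ge0$ by
$$
Y_n^p:=\l_n^{148}\int_{\{\tau_n/2\le t<T\}}\|R_n(t)\|_p^p\,w(t)^{-p}t^{-4}dt\,.
$$
On $\Omega_n$, one has
\begin{align*}
\bE(Y_n^p|\cF_n)&\le CA^{p/2}\l_n^{148}\int_{\tau_n/2}^\infty(\l_n^{1-h}t)^{-3p/2}w^{-p/2-1}t^{-4}dt\\
&\le CA^{p/2}\l_n^{151-3\si p/2}=CA^{p/2}\l_n^{-\si p}\,.
\end{align*}
Indeed, for $t\le1$ we have $w\ge1$, $\l_n^{1-h}t\ge\l_n^\si/2$ and $\tau_n\ge1/\l_n$. For $t\ge1$, the integrand equals $\l_n^{-3(1-h)p/2}t^{-1-\gamma(p/2+1)}$.

Let $\Omega'$ be the event where $\|U^0\|_{C^\a}+\sum_n\|b_n\|_{C^\a}\le H$ and where, for every $n$ such that $\Omega_n$ occurs,
\be\lb{Good}
Y_n\le HA^{1/2}\l_n^{-\si/2}\,,\qquad\|K\star R_n\|_*\le HA^{1/2}T_1\de_n\,.
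\ee
By (\ref{SumB}) and Markov's inequality, $\bP(\Omega')\ge1-(C+\|U^0\|_{C^\a})/H$. We fix $H$ so that $\bP(\Omega')\ge1-\eta$. This choice is independent of $A,\ka$ and $T$. The rest of the proof is deterministic and takes place on $\Omega'$.

We claim that, whenever $\Omega_n$ occurs,
\be\lb{SupR}
\|R_n(t)\|_\infty\le CHA^{1/2}\l_n^{-\si/2}w(t)\qquad\hbox{for }t\ge\tau_n\,.
\ee
Consider the set of $(t',x')$ with $0\le t-t'\le\l_n^{-37}t/2$ and $|x-x'|\le\l_n^{-37}t$. Its volume is comparable to $\l_n^{-148}t^4$, so that the average of $|R_n|$ on it is at most $CY_nw(t)$. Apply Lemma \ref{L-Max} (c) to $f_n$ and to $f_{n+1}$, with $u\le C\l_n^{-36}$. The oscillation of $R_n$ on this set is then at most $CHr^{-3}\l_n^{-4}$. Since $r^{-3}\le C\l_n^3w(t)$ for $t\ge\tau_n$, this proves (\ref{SupR}).

\subsubsection{Low frequencies}

Let $n(t)$ be the least $n\ge0$ such that $\tau_n\le t$. If $E_n\in\cX(\th_n)$, then
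\be\lb{Low}
\|\rho_n(t)\|_\infty\le C_Hw(t)\qquad\hbox{for }n\le n(t)\,.
\ee
For $t\ge1$, we have $n(t)=0$ and use Lemma \ref{L-Max} (a). For $t\le1$, we have $\l_{n(t)}\le2t^{-1/(1-h-\si)}$ and use Lemma \ref{L-Max} (c) together with (\ref{DefSi}).

\subsubsection{The induction}

We prove by induction on $n$ that, for all $j\le n$,
\be\lb{Ind1}
E_j\in\cX(\th_j)\,,\qquad\|\rho_j(t)\|_\infty\le Aw(t)\,,\qquad\|E_{j+1}-E_j\|_*\le\de_j\,,
\ee
and that, for all $j<n$ and $t\ge\tau_j$,
\be\lb{Ind2}
\|\rho_{j+1}(t)-\rho_j(t)\|_\infty\le C_1\l_j^{-\si/2}\big(\|\rho_j(t)\|_\infty+HA^{1/2}w(t)\big)\,.
\ee
The constant $C_1$ is determined below and does not depend on $H,A$ or $\ka_0$.

For $n=0$, use (\ref{Low}) and take $A\ge C_H$. The Hardy--Littlewood--Sobolev inequality gives $\|K\star\rho_0\|_p\le C(Aw)^{2/3-1/p}$. By (\ref{Ints}) and (\ref{Small}), $\|E_1\|_*\le CA\ka_0\le1$.

Assume that (\ref{Ind1})--(\ref{Ind2}) hold at rank $n$.

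\smallskip
\emph{The field $E_{n+1}$ belongs to $\cX(\th_n)$.} By (\ref{Half}), $[\rho_j(t)]_{1/2}\le CAw(\l_j/t)^{1/2}$ for $j\le n$. Interpolating with (\ref{Ind2}) gives
$$
[\rho_{j+1}(t)-\rho_j(t)]_\b\le CAw\,t^{-\b}\l_j^{\b-\si(1-2\b)/2}\qquad\hbox{for }n(t)\le j<n\,.
$$
The exponent of $\l_j$ is negative. For $j=\min(n,n(t))$, interpolation with (\ref{Ind1}) gives $[\rho_j(t)]_\b\le CAw(\l_{n(t)}/t)^\b$. Since $\b+\b/(1-h-\si)\le\frac14$, we find
\be\lb{UnifHol}
[\rho_n(t)]_\b\le CAw(t)\min(t,1)^{-1/4}\,.
\ee
For a probability density $\rho$ and $0<s\le S$, recall the standard potential estimates
\begin{gather*}
\|K\star\rho\|_\infty\le C\|\rho\|_\infty^{2/3}\,,\qquad[\grad K\star\rho]_{1/2}\le C[\rho]_{1/2}\,,\\
\|\grad K\star\rho\|_\infty\le C\big(s^\b[\rho]_\b+(1+\ln(S/s))\|\rho\|_\infty+S^{-3}\big)\,.
\end{gather*}
Take $s=\min(t,1)^{1/(4\b)}$ and $S=1+t$. With (\ref{UnifHol}) and (\ref{Half}), we get $\|E_{n+1}\|_\infty\le C|\ka|Aw^{2/3}$ and
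$$
\|\grad E_{n+1}\|_\infty+(t\th_n)^{1/2}[\grad E_{n+1}]_{1/2}\le C|\ka|A(1+|\ln t|)w\,.
$$
By (\ref{Ints}), $E_{n+1}\in\cX(\th_n)\subset\cX(\th_{n+1})$ provided that $CA\ka_0\le\frac1{10}$.

\smallskip
\emph{The density $\rho_{n+1}$ is at most $Aw$.} Let $V:=E_{n+1}-E_n$. For every $s>0$, one has the interpolation inequality
$$
s^{-1}\|V\|_\infty+\|\grad V\|_\infty\le C\big(s^{-1-3/p}\|V\|_p+s^{1/2}[\grad V]_{1/2}\big)\,.
$$
Take $s=\l_n^{-2\si}t\th_{n+1}$, multiply by $t$ and integrate. Since $E_n,E_{n+1}\in\cX(\th_{n+1})$,
\be\lb{Key}
\int_0^T\Big(\frac{\|V\|_\infty}{\th_{n+1}}+t\|\grad V\|_\infty\Big)dt\le C\l_n^{(2\si+h)(1+3/p)}\de_n+C\l_n^{-\si}\le C\l_n^{-\si}\,.
\ee
Here the first term is at most $C\l_n^{4\si-3(1-h)/2}$, because $2\si+h\le1$ and $3/p\le\si$. Estimate (\ref{Key}) is the comparison between force and thermal speed announced in section \ref{S-Motiv}. By Lemma \ref{L-Max} (a)--(b), used in both directions,
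\be\lb{Drift}
\|D_n(t)\|_\infty\le C\l_n^{-\si/2}\min\big(\|\rho_n(t)+R_n(t)\|_\infty,\|\rho_{n+1}(t)\|_\infty\big)\,.
\ee
Together with (\ref{SupR}), this gives (\ref{Ind2}) for $j=n$ and determines $C_1$.

If $n+1\le n(t)$, then $\rho_{n+1}(t)$ is bounded by (\ref{Low}). Otherwise we iterate (\ref{Ind2}), starting from $j=n(t)$ where (\ref{Low}) applies. Since $\sum_j\l_j^{-\si/2}<\infty$,
$$
\|\rho_{n+1}(t)\|_\infty\le C(C_H+HA^{1/2})w(t)\le Aw(t)\,,
$$
provided that $A$ is large enough in terms of $H$.

\smallskip
\emph{The next increment is at most $\de_{n+1}$.} By (\ref{Drift}), both $\rho_{n+1}$ and $\varrho[E_n,f_{n+1}]$ are bounded by $CAw$. We apply Lemma \ref{L-Contr} with $(y,\xi)$ distributed according to $f_{n+1}$ and $\xi'=\xi$. With (\ref{Good}), this gives
$$
\|E_{n+2}-E_{n+1}\|_*\le|\ka|\big(\|K\star R_n\|_*+\|K\star D_n\|_*\big)\le CA\ka_0\de_n\le\tfrac14\de_n\le\de_{n+1}
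$$
for $\ka_0$ small. The induction is complete.

\subsubsection{Conclusion}

By (\ref{Key}), the fields $E_n$ converge in $L^1(0,T;L^\infty)$ to a field $E$, which satisfies (\ref{WeakField}). Their flows therefore converge to the flow $\Phi_t$ of $E$, uniformly on $\bR^6$ for each $t$. Since $U_n\to U^{in}$ uniformly, $f_n$ converges narrowly to the initial datum $\mu^{in}$, which is (\ref{Mono}) if $\vartheta=0$ and $\rho^{in}M_\vartheta(\xi-U^{in})$ otherwise. Hence $\rho_n(t)$ converges narrowly to the $x$-marginal $\rho(t)$ of $\mu(t):=\Phi_t\#\mu^{in}$.

The functions $\rho_n$ are continuous by Lemma \ref{L-Max} (c). By (\ref{Ind2}), they converge uniformly on $[\tau,T)\times\bR^3$ for each $\tau>0$. Thus $\rho$ is continuous and $E=\ka K\star\rho$, so that $\mu$ solves (\ref{VP}). Statement (b) follows from (\ref{Ind1}) and (\ref{UnifHol}), after multiplying $A$ by a constant. It implies that $\mu$ is admissible and that $E$ is of class $C^1$ in $x$. Uniqueness is given by Lemma \ref{L-Stab}.

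\subsection{Proof of Corollary \ref{C-Holder}}

Let $\cG_j$ be the set of $S^{in}\in C^{1,\a}_b$ for which there is a solution on $[0,1/j)$ with $\|\rho(t)\|_\infty\le jt^{-\gamma}$. Consider a convergent sequence in $\cG_j$. Lemma \ref{L-Stab} (b) with $L_0=1$ shows that the flows converge uniformly, and Lemma \ref{L-Field} shows that the fields converge in $L^1_tL^\infty_x$. The limit is a solution with the same bound. Hence $\cG_j$ is closed, and $\cG:=\bigcup_j\cG_j$ is a Borel set.

Choose $\a<\a'<h$ with (\ref{CondExp}). By Theorem \ref{T-Holder}, $\bP(S^0+\Sigma_h\in\cG)=1$ for every $S^0\in C^{1,\a}_b$. This remains true if we condition on $\|\Sigma_h\|_{C^{1,\a'}}\le H$, an event of positive probability for large $H$ by (\ref{SumB}). Since $\Sigma_h$ is periodic, the conditioned law has compact support in $C^{1,\a}_b$.

\section{Proofs of Theorems \ref{T-Global} and \ref{T-Prev}}\lb{S-Global}

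We need to know how the bounds in Theorem \ref{T-Pf} depend on $\sup f^{in}$. The argument below is that of Pfaffelmoser and Schaeffer \cite{Pf,Sch}; we only keep track of the constants.

\begin{Lem}\lb{L-Pf}
Let $f^{in}$ be a smooth probability density supported in $B(0,R)\subset\bR^6$, with $f^{in}\le F$ and $F\ge1$. Then $\|\rho(t)\|_\infty\le CF^{13}$ for $0\le t\le T<\infty$, where $C$ depends only on $R,T$ and $\ka$.
\end{Lem}

\begin{proof}
Let $\mathcal K(t)$ be the kinetic energy. The usual interpolation gives $\|\rho\|_{5/3}\le CF^{2/5}\mathcal K^{3/5}$. The potential energy is at most $C\|\rho\|^2_{6/5}\le CF^{1/3}\mathcal K^{1/2}$ in absolute value. Conservation of energy yields $\mathcal K\le CF$ and $\|\rho\|_{5/3}\le CF$. Hence, if $0\le g\le\rho(t)$ and $g\le CFP^3$,
\be\lb{Pot}
\big\||\cdot|^{-2}\star g\big\|_\infty\le C\|g\|_{5/3}^{5/9}\|g\|_\infty^{4/9}\le CFP^{4/3}\,.
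\ee
Let $Q-2$ be the largest speed in the support of the solution on $[0,T]$. By (\ref{Pot}), $|E|\le C_2FQ^{4/3}$ with $C_2\ge1$. Set $P:=Q^{4/11}$ and $\tau:=P/(8C_2FQ^{4/3})\le1$. On a time interval $I$ of length at most $\tau$, each velocity varies by at most $P/8$.

Fix $t_0\in I$ and a characteristic $(X^*,\Xi^*)$ in the support. Then
$$
\int_I|E(t,X^*_t)|dt\le C\int_I\int\frac{f^{in}(z)}{|X_t(z)-X^*_t|^2}dzdt\,.
$$
Set $u:=|\Xi_{t_0}(z)|$, $v:=|\Xi_{t_0}(z)-\Xi^*_{t_0}|$ and $d:=P^{4/3}/(u^2v)$. We split the integral into three parts.

The part where $\min(u,v)\le P$ is at most $CFP^{4/3}\tau$ by (\ref{Pot}).

If $\min(u,v)>P$, then $|\Xi_t|$ and $|\Xi_t-\Xi^*_t|$ are comparable to $u$ and $v$ on $I$. Since $\Phi_t$ preserves volume, the part where in addition $|X_t-X_t^*|\le d$ is at most
$$
CF\int_I\int_{P/2\le|\xi|,|\xi-\Xi_t^*|\le2Q}\frac{P^{4/3}\,d\xi dt}{|\xi|^2|\xi-\Xi^*_t|}\le CFP^{4/3}\tau\ln Q\,.
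$$

In the remaining part, one fixed component of $X_t-X^*_t$ has derivative at least $v/2$ on $I$. Therefore
$$
\int_I\min\big(d^{-2},|X_t-X_t^*|^{-2}\big)dt\le\frac C{dv}=Cu^2P^{-4/3}\,.
$$
By the bound on $\mathcal K(t_0)$, this part is at most $CFP^{-4/3}\le CF^2Q^{16/33}\tau$.

Since $P^{4/3}=Q^{16/33}$, the sum of the three parts is at most $CF^2Q^{1/2}\tau$. Covering $[0,T]$ by such intervals gives $Q\le2+R+C(T+1)F^2Q^{1/2}$. Thus $Q\le CF^4$ and $\rho\le CFQ^3\le CF^{13}$.
\end{proof}

\subsection{Proof of Theorem \ref{T-Global}}

Fix $T<\infty$. For $\de\le\frac12$, let $f^{in}_\de$ be the mollification of $\mu^{in}$ in $\bR^6$ at scale $\de$. By (\ref{Frost}), $f^{in}_\de\le C\ell(\de)^{1/14}$. By Theorem \ref{T-Pf} and Lemma \ref{L-Pf}, the corresponding solution satisfies $\|\rho^\de(t)\|_\infty\le C\ell(\de)^{13/14}$ on $[0,T]$.

For $\de'\in\{\de,\de^2\}$, the data $f^{in}_\de$ and $f^{in}_{\de'}$ can be coupled within distance $\de$. Lemma \ref{L-Stab} (b) applies with $\Lambda=C\ell(\de)^{27/28}=o(\ell(\de))$, and gives
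$$
\sup_{t\le T}\sup_{|z-z'|\le\de}|\Phi^\de_t(z)-\Phi_t^{\de'}(z')|\le C\de^{1/2}\,.
$$
Hence, along the sequence $\de=2^{-2^n}$, the flows converge uniformly to a continuous map $\Phi_t$. Set $\mu(t):=\Phi_t\#\mu^{in}$. For $\de$ in this sequence, $\rho(t)$ and $\rho^\de(t)$ can be coupled within distance $C\de^{1/2}$.

Given $0<r<\frac12$, choose $\de$ in the sequence with $r^4\le\de\le r^2$. Then
$$
\rho(t)(B(x,r))\le\rho^\de(t)(B(x,Cr))\le Cr^3\ell(r)\,.
$$
Lemma \ref{L-Field} with $L=C\ell(\de)$ now shows that $E^\de\to\ka K\star\rho$ uniformly. Therefore $\Phi_t$ is the flow of $\ka K\star\rho$, and $\mu$ is an admissible solution on $[0,T)$. Since $T$ is arbitrary, Lemma \ref{L-Stab} (c) concludes the proof.

\subsection{Proof of Theorem \ref{T-Prev}}

For each $C_0$, the set of $S^{in}\in C^1_b$ satisfying (\ref{Frost}) is closed, by Fatou's lemma. The union $\cG$ of these sets is therefore a Borel set.

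Let $\phi\in C^\infty_c((-1,1)^3)$ be equal to $1$ near $[-\frac12,\frac12]^3$. Let $N_n:=2^{2^n}$ and $Q_{n,k}:=N_n^{-1}(k+[-\frac12,\frac12)^3)$ for $k\in\bZ^3$. Let $g_{n,k}$ be independent vectors, uniformly distributed in the unit ball. Set
$$
\Sigma:=\sum_{n\ge1}S_n\,,\qquad S_n(y):=n^{-2}\sum_k\phi(N_ny-k)\,g_{n,k}\cdot(y-k/N_n)\,,
$$
where $k$ runs through the indices such that $Q_{n,k}$ meets the support of $\rho^{in}$. Each $S_n$ lies in a finite dimensional space, and $\|S_n\|_{C^1}\le Cn^{-2}$. Hence the law of $\Sigma$ has compact support in $C^1_b$.

Let $S^0\in C^1_b$ and $U^{in}=\grad(S^0+\Sigma)$. Fix $n$, and condition on all the $S_j$ with $j\ne n$. For a ball $B\subset\bR^6$ of radius $r$, write
$$
\mu^{in}(B)=\sum_kZ_k\,,\qquad Z_k:=\int_{Q_{n,k}}\indc_B(y,U^{in}(y))\rho^{in}(y)dy\in[0,CN_n^{-3}]\,.
$$
For $y\in Q_{n,k}$, the vector $U^{in}(y)$ is the sum of $n^{-2}g_{n,k}$ and of an independent vector. Its law thus has density at most $Cn^6$, and $\sum_k\bE Z_k\le Cn^6r^6$.

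The variable $Z_k$ depends only on the $g_{n,k'}$ with $|k'-k|_\infty\le1$. Within each of the $27$ classes modulo $3\bZ^3$, the $Z_k$ are therefore independent. Chernoff's bound in each class gives constants $C',c>0$ such that
$$
\bP\big(\mu^{in}(B)>C'n^6r^6\big)\le27\exp(-cN_n^3r^6)\,.
$$
Consider the balls with dyadic radius $r\in[N_n^{-1/3},1]$ and center in $\frac r3\bZ^6$. The support of $\mu^{in}$ lies in a fixed bounded set, which meets at most $CN_n^2$ of them. For each of these balls, the probability above is at most $27e^{-cN_n}$. By the Borel--Cantelli lemma, almost surely $\mu^{in}(B)\le C'n^6r^6$ for all large $n$ and all such balls.

Every ball of radius $r/2$ lies in a ball of radius $r$ with center in $\frac r3\bZ^6$. For small dyadic $r$, take the least $n$ with $N_n^{-1/3}\le r$. We conclude that, almost surely,
$$
\sup_z\mu^{in}(B(z,r))=O\big(r^6(\ln\ln(1/r))^6\big)\qquad\hbox{as }r\to0\,.
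$$
This implies (\ref{Frost}), so that $\bP(S^0+\Sigma\in\cG)=1$. The second assertion follows from Theorem \ref{T-Global}.

\section{Proofs of Theorems \ref{T-Folds} and \ref{T-Limits}}\lb{S-CD}

We keep the notation of section \ref{S-Holder}.

\subsection{Proof of Theorem \ref{T-Folds}}

The time $t$ is fixed, and constants may depend on $t$ and $A$. For a dyadic cube $Q$, let $\rho_n^Q,R_n^Q,D_n^Q,\Gamma^Q$ and $\rho^Q$ be obtained by replacing $\rho^{in}$ with $\indc_Q\rho^{in}$, while keeping the same fields. The pointwise estimates of Lemmas \ref{L-Max} (b) and \ref{L-Fluct} hold for these functions, with the same proofs and constants.

Set $|\rho|_j^2:=\sum_Q\|\rho^Q(t)\|_2^2$, where the sum is over the cubes of side $2^{-j}$, and similarly for $\rho_n,R_n,D_n$. Since $\sum_Q\Gamma^Q=\Gamma$, those estimates and (\ref{Key}) give, uniformly in $j$,
$$
\bE\big(\indc_{\Omega_n}|R_n|_j^2\big)\le C\l_n^{-3(1-h)}\,,\qquad\indc_{\Omega'}|D_n|_j^2\le C\l_n^{-\si}\,.
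$$
By (\ref{Repr}), $|\rho_n|_j^2\le\max_Q\|\rho_n^Q(t)\|_\infty\le C2^{-3j}\th_n^{-3}$. On $\Omega'$, every $\Omega_n$ occurs and $\rho_n^Q\to\rho^Q$ narrowly. By lower semicontinuity of the $L^2$ norm,
$$
\bE\big(\indc_{\Omega'}|\rho|_j\big)\le C2^{-3j/2}\th_n^{-3/2}+C\l_n^{-\si/2}\qquad\hbox{for all }n,j\,.
$$
Thus the left hand side tends to $0$ as $j\to\infty$.

Let $\nu_x$ be the conditional law of $y$ under $\rho^{in}$, given $F_t(y)=x$. Then $\rho^Q(t,x)=\nu_x(Q)\rho(t,x)$, so that
$$
|\rho|_j^2\ge\int\sup_y\nu_x(\{y\})^2\rho(t,x)^2dx\qquad\hbox{for all }j\,.
$$
Almost surely on $\Omega'$, the measure $\nu_x$ therefore has no atom for $\rho(t)$-a.e. $x$. It is carried by $F_t^{-1}(\{x\})$, on which $y\mapsto\Xi_t(y,U^{in}(y))$ is one-to-one. Its image under this map is proportional to $\mu(t,x,\cdot)$, which proves the theorem.

\subsection{Proof of Theorem \ref{T-Limits} (a)}

Section \ref{S-Holder} provides $\mu$ and $\mu_\vartheta$ on two events of probability at least $1-\eta$, with the same constants. We work on their intersection. Couple the initial data by $\xi=U^{in}(y)$ and $\xi'=\xi+\vartheta g$, with $g$ a standard Gaussian vector. Both fields have finite norm $\|\cdot\|_*$, by the estimate used for $E_1$. Lemma \ref{L-Contr} gives
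$$
\|E-E_\vartheta\|_*\le CA\ka_0\big(\vartheta+\|E-E_\vartheta\|_*\big)\,.
$$
For $\ka_0$ small, it follows that $\|E-E_\vartheta\|_*\le\vartheta$, and then that $d(t)\le CAt\vartheta$. Integrating (\ref{ForceLp}) bounds the difference of the velocities in $L^p$ by $CA\vartheta$.

\subsection{Proof of Theorem \ref{T-Limits} (b)}

Here $C$ may depend on everything except $\eps$, $t$ and the test function. Write $s=s(\eps)$ and $K_s=K\star\chi_s$, so that $|\grad^jK_s(x)|\le C_j(s+|x|)^{-2-j}$. Let $\Phi^\eps_t$ be the flow of $E^\eps:=\ka K_s\star|\psi_\eps|^2$. Let $\mu^\eps(t):=\Phi^\eps_t\#\mu^{in}$, with $x$-marginal $\rho^\eps(t)$. Let $t_\eps\le T$ be the largest time such that
\be\lb{Boot}
\int_0^{t_\eps}\left(s^{-1}\|E^\eps-E\|_\infty+\|\grad E^\eps\|_\infty\right)dt\le1\,.
\ee
We first show that there are absolute integers $k,N$ such that, for $t<t_\eps$ and $\phi\in C_b^\infty(\bR^6)$,
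\be\lb{Egorov}
|\la W_\eps[\psi_\eps(t)]-\mu^\eps(t),\phi\ra|\le C\eps^{\a/2}s^{-N}\|\phi\|_{C^k}\,.
\ee
Here $\la W_\eps[\psi],\phi\ra=(\psi|\Op(\phi)\psi)$, where $\Op$ is the Weyl quantization. We use two standard bounds on operator norms in $L^2$ \cite[Chapter 4]{Zw}: for some $k$,
$$
\|\Op(\phi)\|\le C\|\phi\|_{C^{k-2}}\,,\quad\big\|\tfrac i\eps[V,\Op(\phi)]+\Op(\grad V\cdot\grad_\xi\phi)\big\|\le C\eps\|V\|_{C^k}\|\phi\|_{C^k}\,.
$$
By (\ref{Boot}), $\Phi^\eps$ and its inverse have bounded first derivatives up to time $t_\eps$. Differentiating the equations of motion shows that each higher derivative is bounded by a fixed power of $1/s$. Apply the commutator bound to $\phi\circ\Phi^\eps_t\circ(\Phi^\eps_\tau)^{-1}$ and integrate over $0\le\tau\le t$. Since the commutator with the Laplacian is exact, this reduces (\ref{Egorov}) to the case $t=0$.

At $t=0$, let $g_\eps(x):=(\pi\eps)^{-3/2}e^{-|x|^2/\eps}$, and let $\widetilde W$ be the Husimi transform, that is, the convolution of $W_\eps[\psi_\eps(0)]$ with $g_\eps(x)g_\eps(\xi)$. Replacing $W_\eps$ by $\widetilde W$ costs $C\eps\|\phi\|_{C^k}$. The function $\widetilde W$ is a probability density with $x$-marginal $g_\eps\star\rho^{in}$, and
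$$
\iint|\xi-U^{in}(x)|^2\widetilde W=\int\big\|(-i\eps\grad-U^{in}(x))\big(g_\eps(x-\cdot)^{1/2}\psi_\eps(0)\big)\big\|_2^2dx\le C\eps^\a\,.
$$
Since $x\mapsto\phi(x,U^{in}(x))$ is of class $C^\a$, this proves (\ref{Egorov}).

Set $c:=1/(2N+2k+10)$. Applying (\ref{Egorov}) to the translates of $K_s$ and $\grad K_s$ gives
$$
\|E^\eps-\ka K_s\star\rho^\eps\|_{C^1}\le Cs^2\,.
$$
Let $a(t):=\sup|X^\eps_t-X_t|$ and $b(t):=\sup|\Xi_t^\eps-\Xi_t|$. By (\ref{Boot}) and (\ref{Lin}), $a\le2Ts$ up to time $t_\eps$. By Theorem \ref{T-Holder} (b), the quantities $\|\rho\|_\infty$, $\|\grad K\star\rho\|_\infty$ and $[\grad K\star\rho]_\b$ are bounded by $m(t):=C(1+t^{-1/2})$. The bounds on $K_s$ and the symmetry of $\chi$ then give
\begin{gather*}
\|K_s\star(\rho^\eps-\rho)\|_\infty\le Cm\ell(s)a\,,\qquad\|\grad K_s\star(\rho^\eps-\rho)\|_\infty\le Cma/s\,,\\
\|(K_s-K)\star\rho\|_\infty\le Cms^{1+\b}\,.
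\end{gather*}
Thus $\|E^\eps-E\|_\infty\le Cm(\ell(s)a+s^{1+\b})$. We apply (\ref{Gron}) with $\Lambda=\ell(s)^{1/2}$ and $\de=s^{1+\b}$, and find $a+b\le Cs^{1+\b/2}$.

Since $\|\ka\grad K_s\star\rho\|_\infty\le\|\grad E\|_\infty$, the integral in (\ref{Boot}) is now at most $\frac1{10}+o(1)$. Hence $t_\eps=T$ for small $\eps$. The conclusion follows from (\ref{Egorov}) and from the bound on $a+b$.

\section{Discussion of the examples}\lb{S-ProofEx}

\subsection{Proof of the statement in Example \ref{E-C1}}

Suppose that such a solution exists. By Lemma \ref{L-Flow}, the map $F_t$ is of class $C^1$ and
$$
|DF_t(0)-I-tDU^{in}(0)|\le\tfrac t5\big(1+|DU^{in}(0)|\big)\,.
$$
The matrix $DF_3(0)$ is thus at distance less than $2$ from $\operatorname{diag}(-2,4,4)$, and its determinant is negative. Since $DF_0(0)=I$, there is $t\in(0,3)$ with $\det DF_t(0)=0$. The set $F_t(B(0,s))$ then has volume $o(s^3)$ as $s\to0$, while its mass is at least $s^3$. Hence $\rho(t)$ is unbounded, a contradiction.

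\subsection{Proof of the statement in Example \ref{E-Focus}}

Suppose that an admissible solution exists. By uniqueness, it is invariant under $O(3)$. Newton's theorem shows that $E$ is radial, with $|E(t,x)|\le Cm(t)|x|\ell(|x|)$.

The particle starting from $se$, where $|e|=1$, is at $R(t,s)e$ at time $t$, with $R(0,s)=s$ and $\d_tR(0,s)=-s^\a$. For small $s$, as long as $t\le2s^{1-\a}$ and $|R|\le4s$, one has
$$
|\d_tR+s^\a|\le Cs\ell(s)\le\tfrac14s^\a\,.
$$
Hence $|R|<4s$ for all $t\le2s^{1-\a}$, and $R$ has exactly one zero $t(s)>0$ in this interval. This zero depends continuously on $s$ and tends to $0$ with $s$. Every small $t>0$ is therefore of the form $t(s)$.

For such a $t$, the whole sphere $|y|=s$ is mapped to the origin. By Lemma \ref{L-Stab} (c), a shell of thickness $c_tr^2$ around this sphere is mapped into $B(0,r)$ for small $r$. Thus $\rho(t)(B(0,r))\ge c'_tr^2$ with $c'_t>0$. This forces $m(t)=\infty$ for all small $t>0$, which contradicts Definition \ref{D-Adm}.

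\end{document}
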